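\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\closes}{\text{ closes}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}

\title[Linking, splitting and closing]{Self-avoiding polygons and walks:\\ linking, splitting and closing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a uniformly chosen $n$-step self-avoiding walk from the origin of $\Z^d$, with law $\W_n$. Let $p_n$ count self-avoiding polygons of length $n$ up to translation, and let $\mu$ be the connective constant. We give short proofs that, in every dimension $d\geq2$,
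\begin{itemize}
\item the probability $\W_n(\Gamma\closes)$ that $\Gamma$ ends next to the origin is $O(n^{-1/2}\log n)$;
\item this probability is at most $n^{-1+1/(2d)+o(1)}$ for a density one set of odd $n$;
\item $\sum_{n\geq N}p_n\mu^{-n}=O(N^{-1+1/d})$.
\end{itemize}
These statements contain Hammond's three theorems on the closing probability and the polygon number. In particular, his planar exponent $4/7$, valid along a subsequence, becomes $3/4$ for almost all lengths, with a proof of under two pages. The main device is to link polygons by single edges and to read the result as a pair of walks.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction}

A long self-avoiding walk should seldom finish beside its starting point. The first power law bound on this probability in general dimension is due to Duminil-Copin, Glazman, Hammond and Manolescu~\cite{DGHM}. Hammond went further in~\cite{CJC}, a work later published as the three articles \cite{Hjoin,Hpattern,Hsnake}. Our purpose is to derive his principal results, in stronger forms, by much shorter arguments.

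\section{The model}

Fix $d\geq2$, and write $e_1,\dots,e_d$ for the standard basis of $\Z^d$. A \emph{walk} of length $n$ is a sequence $\gamma=(\gamma_0,\dots,\gamma_n)$ of distinct points of $\Z^d$ in which consecutive points are neighbours. We set $|\gamma|=n$ and $\gamma_{[i,j]}=(\gamma_i,\dots,\gamma_j)$. Let $c_n$ be the number of length $n$ walks from $0$, let $\W_n$ be the uniform law on them, and let $\Gamma$ be a sample of this law. The walk \emph{closes} if $\Gamma_n$ is a neighbour of $0$. Submultiplicativity of $c_n$ shows that $\mu=\lim c_n^{1/n}$ exists and that $c_n\geq\mu^n$.

A \emph{polygon} is a cycle in the graph $\Z^d$, with no root or orientation. Its length $|P|$ is its number of edges, an even number that is at least four. Let $p_n$ count polygons of length $n$ up to translation. Deleting an edge from a polygon and orienting what remains gives a closing walk, so that
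\begin{equation}\label{e.close}
 \W_{n}(\Gamma\closes)=\frac{2(n+1)\,p_{n+1}}{c_{n}}\qquad\text{for odd } n\geq3 .
\end{equation}
As in~\cite{CJC}, define exponents by $p_n=n^{-\theta_n}\mu^n$ for even $n\geq4$ and $c_n=n^{\xi_n}\mu^n$ for $n\geq2$. The density of a set of odd, or of even, integers is measured relative to that parity class. Unspecified constants depend only on $d$.

\section{Main results}

The first bound holds at every length. The exponent obtained in~\cite{DGHM} was $1/4-\eps$, and \cite[Theorem~2.1]{CJC} raised it to $1/2-\eps$.

\begin{theorem}\label{t.all}
Let $d\geq2$. There is a constant $C$ such that, for every odd $n\geq3$,
\[
 \W_n(\Gamma\closes)\leq C\,n^{-1/2}\log n .
\]
\end{theorem}

Next we count polygons. In the plane, Madras~\cite{Madras95} proved that $\theta_n\geq1/2-o(1)$, and \cite[Theorem~2.3]{CJC} states that $\theta_n\geq3/2-\delta$ on a set of density one. For $d\geq3$, the exponent $2-1/d-\delta$ is reached in~\cite{CJC} for a modified model, in which each edge may be used three times. We do not discuss that model, since we obtain the same exponent for ordinary polygons.

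\begin{theorem}\label{t.poly}
Let $d\geq2$. For every $N\geq4$,
\begin{equation}\label{e.tail}
 \sum_{n\geq N}p_n\,\mu^{-n}\leq 4d\mu^2\,N^{-1+1/d}.
\end{equation}
Consequently, for each $\delta>0$, the even $n$ with $\theta_n\geq2-1/d-\delta$ have density one.
\end{theorem}

The culminating result of~\cite{CJC}, its Theorem~2.4, passes the exponent one-half when $d=2$. It bounds the closing probability by $n^{-4/7+\eps}$ on a set of upper density at least $1/1250$, and it shows that $\lim\theta_n+\lim\xi_n\geq5/3$ if these limits exist. For $d=2$, the next theorem replaces the numbers $4/7$, $1/1250$ and $5/3$ by $3/4$, $1$ and $7/4$.

\begin{theorem}\label{t.most}
Let $d\geq2$.
\begin{enumerate}
\item For each $\eps>0$, the odd $n$ that satisfy
\[
 \W_n(\Gamma\closes)\leq n^{-1+1/(2d)+\eps}
\]
have density one.
\item If $\theta=\lim\theta_n$ and $\xi=\lim\xi_n$ exist in $[0,\infty]$, then $\theta+\xi\geq2-1/(2d)$.
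\end{enumerate}
\end{theorem}

These bounds are not expected to be sharp. The planar predictions, reviewed in~\cite{CJC}, are $\theta=5/2$ and $\xi=11/32$.

\medskip
\noindent{\bf Relation to earlier proofs.}
Sliding one polygon towards another along many different lines is the idea of Madras~\cite{Madras95}. From Hammond~\cite{CJC,Hjoin} we take the summation over the lengths of the polygons, and the division of a joined object into an outward and a return journey. A doubly traversed joining edge and the Loomis--Whitney inequality both appear in his treatment of the modified model.

In those arguments, two polygons are joined to make a third. For ordinary polygons this calls for local surgery, and then for a proof that the site of the surgery can nearly be recovered. We instead map the linked polygons to a \emph{pair of walks}. The two walks need not avoid each other, so there is no surgery. The links are exactly their common edges, so the map is injective. Long chains of polygons then give Theorem~\ref{t.poly}, and chains of two give Theorem~\ref{t.most}. The latter proof needs no polygon number bound, no comparison of polygon laws, and no snake method.

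The proof of Theorem~\ref{t.all} is closer to its predecessors. It is a direct form of the snake method of \cite{DGHM,Hpattern}, and its three ingredients are theirs: decreasing avoidance events, unfolding at an extreme vertex (see also~\cite{Madras14}), and the exchange of patterns that goes back to Kesten~\cite{Kesten}. Those papers argue by contradiction and construct a walk with many initial segments that close easily. We bound the number of such segments in \emph{every} walk. After that, the only estimate needed on pattern fluctuation is an upper bound on the atoms of a hypergeometric law.

\medskip
\noindent{\bf The structure of the paper.}
Part~\ref{p.chains} introduces chains and proves Theorem~\ref{t.poly}. Part~\ref{p.snake}, which can be read on its own, proves Theorem~\ref{t.all}. Part~\ref{p.dumb} proves Theorem~\ref{t.most} and relies only on Section~\ref{s.chains}. Two classical results are quoted, each stated where it is used: the Loomis--Whitney inequality and, for Theorem~\ref{t.all} alone, Kesten's pattern theorem.

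\part{Polygon numbers via chains}\label{p.chains}

\section{Linking polygons and splitting chains}\label{s.chains}

\subsection{Shadows and links}
Let $\pi_r:\Z^d\to\Z^{d-1}$ forget the $r$th coordinate. The images of the vertex set of a polygon under $\pi_1,\dots,\pi_d$ are its \emph{shadows}. The Loomis--Whitney inequality~\cite{LW} states that $\prod_{r=1}^d|\pi_r(A)|\geq|A|^{d-1}$ for every finite $A\subset\Z^d$. Hence
\begin{equation}\label{e.shadow}
 \text{a polygon of length at least $N$ has a shadow of size at least $N^{1-1/d}$.}
\end{equation}

\begin{lemma}\label{l.link}
Let $P$ and $Q$ be polygons for which $\pi_r(P)$ meets $\pi_r(Q)$. For some $s\in\Z$, the polygon $Q+se_r$ shares no vertex with $P$ and is connected to $P$ by an edge parallel to $e_r$.
\end{lemma}

\noindent{\bf Proof.}
Let $s-1$ be the greatest integer for which $Q+(s-1)e_r$ shares a vertex $y$ with $P$. The edge from $y$ to $y+e_r$ has the required property. \qed

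\subsection{Chains and their strands}

\begin{definition}
A \emph{chain} consists of pairwise vertex-disjoint polygons $P_1,\dots,P_k$, together with two distinct vertices $x_i,y_i$ of each $P_i$, such that $y_i$ neighbours $x_{i+1}$ for $1\leq i<k$. The edges $\{y_i,x_{i+1}\}$ are its \emph{links}.
\end{definition}

Each $P_i$ is the union of two arcs from $x_i$ to $y_i$. Choose one arc in each polygon, and concatenate the chosen arcs with the links to form a path $\omega$ from $x_1$ to $y_k$. The remaining arcs, with the same links, form a path $\omega'$. We call $(\omega,\omega')$ a pair of \emph{strands} of the chain.

\begin{lemma}\label{l.split}
The strands are walks, and $|\omega|+|\omega'|=\sum_i|P_i|+2(k-1)$. The pair $(\omega,\omega')$ determines the chain.
\end{lemma}

\noindent{\bf Proof.}
The strands are self-avoiding because the polygons are disjoint. Every polygon edge lies in exactly one strand, and every link lies in both. This gives the total length, and identifies the links as the common edges. Deleting the links cuts each strand into $k$ arcs, and the two $i$th arcs determine $P_i$, $x_i$ and $y_i$. \qed

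\section{Long chains: the proof of Theorem~\ref{t.poly}}

Fix a coordinate $r$ and an integer $K\geq1$. Let $\mathcal F$ be the set of translation classes of polygons $P$ with $|\pi_r(P)|\geq2K$, and set $F(z)=\sum_{P\in\mathcal F}z^{|P|}$.

\begin{proposition}\label{p.F}
$F(1/\mu)\leq\mu^2/K$.
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{t.poly}.}
Take $K=\lfloor N^{1-1/d}/2\rfloor\geq N^{1-1/d}/4$ and sum over the $d$ choices of $r$. By~\eqref{e.shadow}, this proves~\eqref{e.tail}. An even $n\in[N,2N)$ with $\theta_n<2-1/d-\delta$ contributes at least $N^{-2+1/d+\delta}/4$ to the left side of~\eqref{e.tail}. There are therefore $O(N^{1-\delta})$ such $n$. Summing over dyadic scales, we see that the exceptional set has density zero. \qed

\medskip
\noindent{\bf Proof of Proposition~\ref{p.F}.}
We will arrange any $k$ members of $\mathcal F$ into a chain in $K^{k-1}$ ways. The point is to make consecutive shadows overlap so slightly that no other pair of shadows meets.

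Order $\Z^{d-1}$ lexicographically; this order is invariant under translation. For a finite set $A$ with at least $2K$ points, let $\lo(A)$ be its $K$th smallest point and $\hi(A)$ its $K$th largest, so that $\lo(A)<\hi(A)$. Given two such sets $A$ and $A'$, let $t$ be any of the $K$ largest points of the difference set $A-A'$. Then $A'+t$ meets $A$. The difference set has $K$ points that are at least $\max A-\lo(A')$, and also $K$ points that are at least $\hi(A)-\min A'$. So $t$ is at least each of these two values, which is to say that
\begin{equation}\label{e.order}
 \max A\leq\lo(A'+t)\qquad\text{and}\qquad\hi(A)\leq\min(A'+t).
\end{equation}

Now take a sequence of $k\geq2$ members of $\mathcal F$, and place the first, $P_1$, anywhere. Once $P_i$ has been placed, with shadow $A_i=\pi_r(P_i)$, position the next shadow relative to $A_i$ in one of the $K$ ways just described. Then use Lemma~\ref{l.link} to place $P_{i+1}$ and to select a link $\{y_i,x_{i+1}\}$. By~\eqref{e.order}, the sequence $\min A_i$ is increasing, and
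\[
 \max A_{i-1}\leq\lo(A_i)<\hi(A_i)\leq\min A_{i+1}\qquad(1<i<k).
\]
Thus non-consecutive polygons have disjoint shadows. Moreover $x_i\neq y_i$ for $1<i<k$, because $\pi_r(x_i)\in A_{i-1}$ and $\pi_r(y_i)\in A_{i+1}$. Choosing any $x_1\neq y_1$ in $P_1$ and any $y_k\neq x_k$ in $P_k$, we obtain a chain.

Translate the chain so that $x_1=0$, and select a pair of strands. By Lemma~\ref{l.split}, this pair of walks from $0$ determines the $k$ members of $\mathcal F$ and the $k-1$ choices of relative position. Hence, for $0<z<1/\mu$,
\[
 (Kz^2)^{k-1}F(z)^k\leq\Big(\sum_{n\geq0}c_nz^n\Big)^2<\infty .
\]
Taking $k$th roots and letting $k\to\infty$ gives $Kz^2F(z)\leq1$. Finally, let $z\uparrow1/\mu$. \qed

\part{The closing probability at every length}\label{p.snake}

In this part, $n$ is a large odd integer and $N=n+1$. If $p_N<N^{-2}\mu^n$, then \eqref{e.close} and $c_n\geq\mu^n$ bound the closing probability by $2/N$. In proving Theorem~\ref{t.all}, we may therefore assume that
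\begin{equation}\label{e.many}
 p_N\geq N^{-2}\mu^n .
\end{equation}

\section{A direct form of the snake method}

\subsection{Half-space walks and loops}
Order $\Z^d$ lexicographically. Let $H_j$ be the set of length $j$ walks that start at $0$ and have $0$ as their least vertex, and put $h_j=|H_j|$. If $\phi\in H_j$ and $\gamma\in H_m$, then $\phi$ and $-\gamma$ meet only at $0$. The reversal of $\phi$ followed by $-\gamma$ is thus a walk, and so
\begin{equation}\label{e.unfold}
 h_jh_m\leq c_{j+m}.
\end{equation}
A \emph{loop} is an oriented polygon whose least vertex is $0$, written as a path from $0$ to $0$. There are $2p_N$ loops of length $N$, and each proper initial segment of a loop lies in some $H_j$.

\subsection{Sticky walks}
Fix an integer $k\in[N/4,3N/4]$ and a number $\delta>0$, and set $m=N-k$.

\begin{definition}
For $j\geq1$ and $\phi\in H_j$, let $a(\phi)$ be the number of $\gamma\in H_m$ that visit none of $\phi_1,\dots,\phi_{j-1}$. Let $b(\phi)$ be the number of these $\gamma$ that end at $\phi_j$. We call $\phi$ \emph{sticky} if
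\[
 b(\phi)>\delta\big(a(\phi)+h_m/N\big).
\]
\end{definition}

Note that $m$ does not vary with $j$. When $j=k$, the quantity $b(\phi)$ is the number of length $N$ loops that begin with $\phi$. Stickiness is a version of the notion of a charming index in~\cite{CJC}. The added term $h_m/N$ is what makes the next lemma hold for every walk.

\begin{lemma}\label{l.few}
For any $\ell$ and any $\phi\in H_\ell$, at most $\delta^{-1}\log(N+1)$ of the segments $\phi_{[0,j]}$, $1\leq j\leq\ell$, are sticky.
\end{lemma}

\noindent{\bf Proof.}
For $0\leq j\leq\ell$, put
\[
 f_j=h_m/N+\#\{\gamma\in H_m:\gamma\text{ visits none of }\phi_1,\dots,\phi_j\}.
\]
This sequence is non-increasing, and $f_0/f_\ell\leq N+1$. If $\phi_{[0,j]}$ is sticky, then
\[
 f_j\leq f_{j-1}-b(\phi_{[0,j]})<(1-\delta)f_{j-1}\leq e^{-\delta}f_{j-1}.
\]
This can happen at most $\delta^{-1}\log(N+1)$ times. \qed

In the next section, we pass from this count over all $j$ to a statement about $j=k$.

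\begin{proposition}\label{p.half}
There is a constant $C_0$ with the following property. Let $N$ be large and satisfy~\eqref{e.many}, and let $\delta=C_0N^{-1/2}\log(N+1)$. For each $k\in[N/4,3N/4]$, the segment $\tau_{[0,k]}$ is sticky for at most half of the loops $\tau$ of length $N$.
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{t.all}.}
Counting the loops for which $\tau_{[0,k]}$ is not sticky, we find that
\[
 p_N\leq\sum_{\phi\in H_k\text{ not sticky}}b(\phi)\leq\delta\sum_{\phi\in H_k}a(\phi)+\delta\,h_kh_m/N .
\]
Let $c_{n,k}$ count the length $n$ walks from $0$ that reach their least vertex at time $k-1$. If $\gamma$ is counted by $a(\phi)$, then the reversal of $\phi_{[0,k-1]}$ followed by $\gamma$ is a translate of such a walk. It determines $(\phi,\gamma)$ except for the last step of $\phi$, so $\sum_{\phi\in H_k} a(\phi)\leq2d\,c_{n,k}$. Also, $h_kh_m\leq2d\,h_{k-1}h_m\leq2d\,c_n$ by~\eqref{e.unfold}. Thus
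\[
 p_N\leq2d\,\delta\,(c_{n,k}+c_n/N).
\]
Sum this over $N/2$ values of $k$. Since $\sum_kc_{n,k}\leq c_n$, we obtain $Np_N/2\leq3d\,\delta\,c_n$. By~\eqref{e.close}, the closing probability is at most $12d\,\delta$. \qed

\section{Exchanging patterns: the proof of Proposition~\ref{p.half}}

\subsection{Two patterns}
We need two walks whose lengths differ by two, but which present the same obstacle to any other walk. List the neighbours of $0$ other than $e_1$ as
\[
 (v_1,\dots,v_{2d-1})=(e_2,\dots,e_d,\,-e_1,\,-e_2,\dots,-e_d).
\]
Consecutive vectors in this list are orthogonal, so
\[
 \rho=(4e_2,\;3e_2,\;2e_2,\;v_1,\;v_1+v_2,\;v_2,\;v_2+v_3,\;\dots,\;v_{2d-1})
\]
is a walk. Its vertices have non-positive first coordinate. Let $\rho^*$ be its image under the reflection that exchanges $0$ and $e_1$.

The \emph{type I pattern} follows $\rho$, steps from $-e_d$ to $e_1-e_d$, and follows $\rho^*$ backwards. The \emph{type II pattern} replaces the middle step by the detour $(-e_d,\,0,\,e_1,\,e_1-e_d)$. We call $\{0,e_1\}$ the \emph{core}. The patterns enclose the core, in the sense that every vertex outside the core and adjacent to it is a vertex of both patterns, and is not one of their endpoints.

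A \emph{slot} of a walk or loop is a segment that is a translate of either pattern. To \emph{switch} a slot is to replace it by the corresponding translate of the other pattern.

\begin{lemma}\label{l.switch}
\leavevmode
\begin{enumerate}
\item Distinct slots have no step in common.
\item Switching a slot of a loop produces a loop, and neither creates nor destroys any other slot.
\item Let $\phi$ and $\phi'$ be proper initial segments of loops, and suppose that $\phi'$ arises from $\phi$ by switching slots of $\phi$. Then $\phi'$ is sticky if and only if $\phi$ is.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
(1) Neither pattern is an initial segment of the other. Each starts with three steps $-e_2$ and ends with a step $+e_2$. Neither contains another run of three steps $-e_2$, because the fourth step is $v_2\neq-e_2$ and the second coordinate then stays in $[-1,1]$ until the final ascent. So no slot can begin with a step of another.

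(2) The loop does not visit the core of a type I slot. If it did, it would use an edge from the core to an enclosing vertex, and that vertex already has two edges in the slot. Hence switching produces a polygon. Its least vertex is still $0$, because both core vertices exceed the enclosing vertex that corresponds to $-e_1$. By (1), the other slots survive. Applying this to the reverse switch shows that no new slot appears.

(3) The two walks have the same endpoints, and their sets of remaining vertices differ only within cores. These cores do not contain $0$, and their enclosing vertices belong to both sets. A walk from $0$ therefore avoids one set exactly when it avoids the other. So $a(\phi)=a(\phi')$ and $b(\phi)=b(\phi')$. \qed

We use Kesten's pattern theorem in the following form; see \cite[Theorem~1]{Kesten} or \cite[Theorem~7.2.3]{MS}.

\begin{quote}
\emph{Let $\chi$ be a walk, and suppose that there are walks containing arbitrarily many translates of $\chi$ as segments. Then there are $\alpha>0$ and $\mu_0<\mu$ such that, for all large $j$, at most $\mu_0^{\,j}$ walks of length $j$ from $0$ contain fewer than $\alpha j$ such translates.}
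\end{quote}

Both patterns satisfy the hypothesis, because their translates by multiples of $4e_1$ can be connected along the line $4e_2+\Z e_1$. Fix $\alpha\in(0,1/2)$ and $\mu_0<\mu$ that serve for both.

\subsection{Moving length between the two ends of a loop}

\noindent{\bf Proof of Proposition~\ref{p.half}.}
Set $L=\lfloor N/8\rfloor$ and $M=\lfloor\alpha L\rfloor$. Call a loop $\tau$ of length $N$ \emph{good} if, in each of the segments $\tau_{[0,M]}$, $\tau_{[0,L]}$ and $\tau_{[N-L,N]}$, the number of slots of each type is at least $\alpha$ times the length of the segment. A loop is determined by any one of these segments together with the complementary arc. So the number of loops that are not good is at most
\[
 2\mu_0^M c_{N-M}+4\mu_0^Lc_{N-L},
\]
which is exponentially small compared with $\mu^N$. By~\eqref{e.many}, at least three quarters of the loops are good when $N$ is large.

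In a loop with at least $2M$ slots, call the first $M$ and the last $M$ slots \emph{active}. Declare two such loops equivalent if one arises from the other by permuting the types of the active slots. This preserves length, and it is an equivalence relation by Lemma~\ref{l.switch}(1) and~(2). It suffices to show that, in every class containing a good loop, at most a quarter of the members have a sticky initial segment of length $k$.

Fix a good loop $\tau$. Let $t$ of its active slots be of type II, and let $x$ of these be among the first $M$. All slots of $\tau_{[0,M]}$ are active, so $\alpha M\leq t\leq(2-\alpha)M$. Choose $\tau'$ uniformly from the class of $\tau$, and let $X$ count the type II slots among its first $M$. If $Y$ and $Y'$ are independent binomial variables with parameters $M$ and $t/(2M)$, then, for every $y$,
\begin{equation}\label{e.atom}
 \Prob(X=y)=\frac{\binom My\binom M{t-y}}{\binom{2M}t}
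 =\frac{\Prob(Y=y)\,\Prob(Y'=t-y)}{\Prob(Y+Y'=t)}\leq C_1N^{-1/2}.
\end{equation}
Indeed, $t/(2M)$ is bounded away from $0$ and $1$, so Stirling's formula shows that each probability in the numerator is $O(M^{-1/2})$ and that the denominator is of order $M^{-1/2}$.

Put $J=k-2(X-x)$. Since $|J-k|\leq2M\leq N/8$, we have $L\leq J\leq N-L$. Thus $\tau_{[0,J]}$ contains the first $M$ slots of $\tau$ and no step of the last $M$. The switches that turn $\tau$ into $\tau'$ change the length of this segment by $2(X-x)$, and so turn it into $\tau'_{[0,k]}$. By Lemma~\ref{l.switch}(3), $\tau'_{[0,k]}$ is sticky exactly when $\tau_{[0,J]}$ is. Lemma~\ref{l.few}, applied to the fixed walk $\tau_{[0,N-1]}$, shows that this occurs for at most $\delta^{-1}\log(N+1)$ values of $X$. By~\eqref{e.atom},
\[
 \Prob\big(\tau'_{[0,k]}\text{ is sticky}\big)\leq C_1N^{-1/2}\,\delta^{-1}\log(N+1)=C_1/C_0 .
\]
The choice $C_0=4C_1$ completes the proof. \qed

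\part{Beyond the exponent one-half}\label{p.dumb}

\section{Chains of two polygons: the proof of Theorem~\ref{t.most}}

Suppose that the closing probability is high at many lengths. Then chains of two polygons are plentiful, and their strands supply many pairs of walks with a common endpoint. Two independent walks rarely share an endpoint, unless it lies in a small set of popular sites. A polygon, however, visits each popular site at most once. The next proposition is the outcome of comparing these facts. Write $\beta=1-1/(2d)$.

\begin{proposition}\label{p.weak}
Let $N\geq2$ be an integer, let $\lambda>0$, and set
\[
 B=\big\{n\in[2N,3N)\text{ even}:\ \W_{n-1}(\Gamma\closes)\geq\lambda N^{-\beta}\big\}.
\]
Then $|B|\leq9d\,\lambda^{-1/2}N$.
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{t.most}.}
(1) Take $\lambda=N^\eps/3$. If $n+1\in[2N,3N)$, then $n^{-\beta+\eps}\geq\lambda N^{-\beta}$. So only $O(N^{1-\eps/2})$ odd $n$ in this range violate the stated bound. Summing over a geometrically increasing sequence of such ranges shows that the violations have density zero.

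(2) We may suppose that $\theta+\xi$ is finite. Then $\W_n(\Gamma\closes)=n^{1-\theta-\xi+o(1)}$ for odd $n$, by~\eqref{e.close}. Part (1) now forces $\theta+\xi-1\geq\beta$. \qed

\medskip
\noindent{\bf Proof of Proposition~\ref{p.weak}.}
Assume that $B$ is non-empty. By~\eqref{e.close} and the bound $c_{n+1}\leq4d^2c_{n-1}$,
\begin{equation}\label{e.kappa}
 p_n\geq\kappa\,c_{n+1}\quad\text{for all }n\in B,\qquad\text{where }\ \kappa=\frac{\lambda N^{-\beta}}{24d^2N}.
\end{equation}

\noindent{\bf Step one: an upper bound for pairs of walks.}
For $z\in\Z^d$, let
\[
 G(z)=\sum_{s\in B}\W_{s+1}(\Gamma_{s+1}=z),
\]
so that $\sum_zG(z)=|B|$. Set $V=|B|^2/(2N)$, and call $z$ \emph{popular} if $G(z)>|B|/V$. There are at most $V$ popular sites, and
\begin{equation}\label{e.upper}
 T:=\sum_{z\text{ not popular}}G(z)^2\leq|B|^2/V=2N .
\end{equation}
Give an ordered pair of walks $(\omega,\omega')$ the weight $1/(c_{|\omega|}c_{|\omega'|})$. Then $T$ is the total weight of the pairs of walks from $0$ that have lengths in $B+1$ and end at a common site which is not popular.

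\medskip
\noindent{\bf Step two: a lower bound from linked polygons.}
Fix one of the $N$ even numbers $S\in[4N,6N)$, and set
\[
 R_S=\{s\in B:S-s\in B\},\qquad u_s=c_{s+1}\,c_{S-s+1},\qquad U=\sum_{s\in R_S}u_s .
\]
Supposing $R_S$ to be non-empty, we bound from below the contribution to $T$ of the pairs with total length $S+2$.

A \emph{dumbbell} is an ordered pair $(P,Q)$ of vertex-disjoint polygons together with an edge between them, considered up to translation. Take any $n\in R_S$, and any polygons $P$ and $Q$ of lengths $n$ and $S-n$. By~\eqref{e.shadow}, there is an $r$ for which at least $N^{1-1/d}$ translates of $\pi_r(Q)$ meet $\pi_r(P)$. Lemma~\ref{l.link} turns these translates into distinct dumbbells. In view of~\eqref{e.kappa}, the number of dumbbells so obtained is at least
\begin{equation}\label{e.dumb}
 N^{1-1/d}\sum_{n\in R_S}p_n\,p_{S-n}\geq\kappa^2N^{1-1/d}\,U .
\end{equation}

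Fix one of these dumbbells. List the vertices of its polygons in cyclic order as $P(0),P(1),\dots$ and $Q(0),Q(1),\dots$, where the connecting edge is $\{P(0),Q(0)\}$. Fix also one of the $N$ integers $i\in[N,2N)$. For every $s\in R_S$, both $i$ and $s-i$ lie in $[1,2N-1]$, while both polygons have length at least $2N$. The dumbbell therefore becomes a chain when we take $x_1=P(i)$ and $y_2=Q(s-i)$. One strand is
\[
 \omega=\big(P(i),P(i-1),\dots,P(0),Q(0),Q(1),\dots,Q(s-i)\big),
\]
of length $s+1$. The other strand $\omega'$ has length $S-s+1$. Translate them to start at $0$. The pair has weight $1/u_s$, and its common endpoint is $Q(s-i)-P(i)$. By Lemma~\ref{l.split}, the pair determines the dumbbell, $i$ and $s$, so no pair is produced twice.

As $s$ varies, these endpoints are distinct, because $Q$ is self-avoiding. The set $R'$ of $s\in R_S$ for which the endpoint is not popular thus has at least $(|R_S|-V)_+$ elements, where $x_+=\max\{x,0\}$. By the Cauchy--Schwarz inequality,
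\[
 \sum_{s\in R'}\frac1{u_s}\geq\frac{|R'|^2}{U}\geq\frac{(|R_S|-V)_+^2}{U}.
\]
Sum over the $N$ values of $i$ and over the dumbbells counted in~\eqref{e.dumb}. The factor $U$ cancels, which is why no regularity of the sequence $c_n$ is needed. Summing also over $S$, and noting that $2-1/d=2\beta$, we arrive at
\begin{equation}\label{e.lower}
 T\geq\kappa^2N^{2\beta}\sum_S(|R_S|-V)_+^2 .
\end{equation}

\medskip
\noindent{\bf Step three: comparing the bounds.}
We have $\sum_S|R_S|=|B|^2=2NV$. As $S$ takes $N$ values, the average of $|R_S|-V$ equals $V$. By convexity, the sum in~\eqref{e.lower} is at least $NV^2$. Together, \eqref{e.upper} and~\eqref{e.lower} now give $\kappa N^{\beta}V\leq\sqrt2$. Substituting the values of $\kappa$ and $V$, we find that
\[
 \lambda\,|B|^2\leq48\sqrt2\,d^2N^2\leq(9dN)^2,
\]
which is the claimed bound. \qed

\end{document}
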